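\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CW}{\mathcal W}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\bmin}{\bar\mu_{\min}}
\newcommand{\bmax}{\bar\mu_{\max}}

\title{Explicit Mordell--Lang Bounds for Curves in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a curve of genus $g\ge2$ over any field, not definable over the algebraic closure of the prime field. We prove that a subgroup of rank $r$ of its Jacobian contains at most $10^{61}g^{71}(1+\log(2g)/g^2)^r$ points of $C$. This carries the quantitative Mordell theorem of Yu--Yuan--Zhou to positive characteristic, with constants independent of the characteristic and a smaller base. The proof uses slopes of vector bundles in place of Diophantine approximation.
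\end{abstract}

\section{Introduction}

In characteristic zero, the work of Vojta \cite{Voj}, Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Kuh} shows that a curve of genus $g\ge2$ has at most $c_1(g)c_2(g)^r$ points in a subgroup of rank $r$ of its Jacobian. Both constants were recently made explicit.

\begin{thm}[Yu--Yuan--Zhou {\cite[Theorem 1.2]{YYZ}}]\label{yyz}
Suppose that $K$ has characteristic $0$. Let $C/K$ be a curve of genus $g\ge2$ with Jacobian $J$, let $\alpha\in\mathrm{Pic}^1(C)$, and let $\Lambda\subset J(K)$ be a subgroup of finite rank $r$. Then
$$\#((C(K)-\alpha)\cap\Lambda)\le10^{13}g^8\min\Big\{1+\frac5{4\sqrt g},\,1+\frac{3\log g}g\Big\}^{r}.$$
\end{thm}

In characteristic $p$, the Mordell conjecture is due to Samuel \cite{Sam}, and purely inseparable points were treated by Kim \cite{Kim2} and R\"ossler \cite{Ros}. For curves not defined over $K^p$, Buium--Voloch \cite{BV} proved the bound
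$$\#(\Lambda/p\Lambda)\cdot(3p)^g(8g-2)\,g!.$$
Pacheco--Pazuki \cite{PP} gave bounds for curves defined over $K^p$, again depending on $p$. Bounds independent of $p$ were found by Looper--Silverman--Wilms \cite{LSW} for torsion points and by Koymans--Pagano \cite{KP} for the unit equation. Lin--Lu--Yap \cite{LLY} proved a uniform gap principle in characteristic $p$.

The explicit bounds of \cite{Yu,YYZ} are confined to characteristic zero, even over function fields. They rest on Dyson's lemma, which fails for graphs of Frobenius.

\subsection{Main theorem: all characteristics}

Call $C/K$ \emph{non-isotrivial} if $C_{\overline K}$ does not descend to the algebraic closure of the prime field.

\begin{thm}\label{main}
Let $K$ be any field and $C/K$ a non-isotrivial curve of genus $g\ge2$ with Jacobian $J$. For every $\alpha\in\mathrm{Pic}^1(C)$ and every subgroup $\Lambda\subset J(K)$ of finite rank $r$,
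$$\#((C(K)-\alpha)\cap\Lambda)\le10^{61}g^{71}\Big(1+\frac{\log(2g)}{g^2}\Big)^{r}.$$
\end{thm}

The field may be algebraically closed and $\Lambda$ may be divisible, so inseparable points are included. In characteristic $p$ the hypothesis is necessary, because a curve over $\overline\FF_p$ contains infinitely many torsion points. In characteristic zero the theorem lowers the base $1+3\log g/g$ of \cite[Theorem 1.5]{YYZ}. It says nothing new about curves over $\overline\QQ$.

\subsection{Some consequences}

Theorems \ref{yyz} and \ref{main} together cover every curve for which a finite bound can hold.

\begin{cor}
With $10^{61}g^{71}$ in place of $10^{13}g^8$, Theorem \ref{yyz} holds over every field, provided that $C_{\overline K}$ does not descend to a finite field.
\end{cor}

The bound of Theorem \ref{main} is at most $10^{61}g^{71}(2g)^{r/g^2}$, so it is polynomial in $g$ for $r=O(g^2)$. The corresponding range in Theorem \ref{yyz} is $r=O(g)$.

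Let $K$ be a global function field of genus $g_K$, and let $f$ be the degree of the conductor of $J$. The Ogg--Shafarevich formula \cite{Ray} gives $\rk J(K)\le4gg_K+f$. Hence a non-isotrivial $C/K$ satisfies
$$\#C(K)\le10^{61}g^{71}(2g)^{(4gg_K+f)/g^2},$$
whatever the field of constants.

\subsection{Moving points}

Let $\partial$ be a derivation of $K$ and $\Sigma\subset C(K)$ a finite set. The Kodaira--Spencer class $\KS(C,\Sigma)\in H^1(C,T_C(-\Sigma))$ is the obstruction to extending $\partial$ to a derivation of $\mathcal O_C$ preserving the ideal of $\Sigma$. Call $P\in C(K)$ \emph{moving} if $\KS(C,P)\ne0$.

If $\KS(C)\ne0$, as in the setting of Buium--Voloch, every point is moving. If $C$ is defined over the constants of $\partial$, the moving points are those not rational over the constants. Theorem \ref{main} is deduced from the following result, in which $C$ may be isotrivial.

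\begin{thm}\label{moving}
Let $C$ be a curve of genus $g\ge2$ over a field $K$ with a derivation, let $\alpha\in\mathrm{Pic}^1(C)$, and let $\Lambda\subset J(K)$ have rank at most $r$. Put $\ell=\lceil(r+3)/(3g^2)\rceil+14$. The number of moving points $P$ with $P-\alpha\in\Lambda$ is at most
$$5\cdot10^5\,g\,(g+r)\log(g+r)\binom{r+3+\ell}{\ell}\ \le\ 10^{18}g^{35}\Big(1+\frac{\log(2g)}{g^2}\Big)^r.$$
If $r+3\le0.98g^2$, the first bound also holds with $\ell=1$.
\end{thm}

In this theorem the power $g^2$ in the base is optimal.

\begin{thm}\label{sharp}
For every integer $m\ge1$ there is a curve of genus $g=3^{8m^3}$, over a differential field of characteristic $3$, with at least $g^{m/16}$ moving points in a subgroup of rank at most $4g^{2+1/(8m)}$. Consequently the bound of Theorem \ref{moving} cannot be replaced by $cg^c(1+g^{-2-\varepsilon})^r$ for any $c,\varepsilon>0$.
\end{thm}

These examples are isotrivial. We do not know whether $g^2$ is optimal in Theorem \ref{main}, or whether the count is subexponential in $r$ for fixed $g$.

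\subsection{Ideas of the proof}

\subsubsection*{Ranges of heights}
We show that the heights of moving points occupy $O(g+r)$ intervals, each with endpoints in ratio $(g+r)^{O(1)}$ (Theorem \ref{ranges}). This takes the place of Vojta's inequality.

A linear relation between a point $P$ and points of smaller height gives a logarithmic form $dF/F$. Its products with regular forms are killed by the Kodaira--Spencer class. This forces the height of $P$ to lie near a jump of a certain Harder--Narasimhan filtration.

The estimate behind this step is a quantitative form of Grauert's argument \cite{Gra}; compare Kim \cite{Kim1}. The ampleness it uses goes back to Martin-Deschamps \cite{MD} and also underlies \cite{BV}. Interval statements of this shape are familiar from the subspace theorem \cite{EF}.

\subsubsection*{Inseparable points}
In characteristic $p$, the points of each fixed inseparable degree are moving for a suitable derivation. We show that only $(g+r)^{O(1)}$ degrees occur (Theorem \ref{levels}).

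The $2$-jets of the points lie on one variety, which maps onto a Frobenius twist of $C$ for each large degree. Counting parameters, too many degrees would give a polynomial relation of small degree among $s^{p^{e_1}},s^{p^{e_2}},\dots$, with $s$ transcendental. This is impossible when the $e_i$ are far apart.

\subsubsection*{Sphere packing}
Points of comparable height are counted by the method of Kabatiansky--Levenshtein \cite{KL}, in the spectral form of Barg--Nogin \cite{BN}. Only Mumford's angle $\arccos(1/g)$ appears, and Vojta's angle $\arccos(1/\sqrt g)$ does not. This accounts for the $g^2$ in the base.

\subsection{Notation and terminology}

Curves are smooth, projective and geometrically connected, except for plane curves and curves inside a given variety. The \emph{rank} of a finite set of points of $C$ is the rank of the subgroup of $J$ generated by their differences. We write $M=g+r$. In characteristic $p$, a superscript $(q)$ means that all coefficients are raised to the power $q=p^e$.

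\section{Preliminaries on fibered surfaces}

\subsection{Choice of constants}

\begin{lem}\label{constants}
Let $\Omega$ be algebraically closed, and let $t_1,\dots,t_n\in\Omega$, $n\ge1$, be transcendental over the prime field. There is an algebraically closed subfield $k$, containing no $t_i$, with $\operatorname{trdeg}(\Omega/k)=1$.
\end{lem}

\begin{proof}
Take $k$ maximal among the algebraically closed subfields containing no $t_i$. If $\operatorname{trdeg}(\Omega/k)\ge2$, there are infinitely many algebraically closed subfields of transcendence degree one over $k$. Any two meet in $k$, so one of them contains no $t_i$. This contradicts maximality.
\end{proof}

\subsection{Heights}\label{setting}

Let $B$ be a curve over an algebraically closed field $k$. Let $C/k(B)$ be a curve of genus $g\ge2$ with semistable minimal regular model $\pi:X\to B$. We identify rational points with sections, and put
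$$\omega=\omega_{X/B},\qquad w_0=\omega\cdot\omega,\qquad h(P)=\omega\cdot P.$$

Let $w=\bar\omega_a^2$ be Zhang's admissible self-intersection \cite{Zh93}. Let $G(P,Q)=\sum_vg_v(P,Q)$ be the sum of the admissible Green functions of the reduction graphs. Let $\langle P,Q\rangle$ and $|P|$ denote the N\'eron--Tate pairing and seminorm of the theta divisor, applied to the classes $P-\omega_C/(2g-2)$.

The following facts are known in every characteristic.

\begin{thm}\label{known}
\begin{enumerate}
\item[(1)] The bundle $\omega$ is nef. If $C$ is not isotrivial over $k$, then $w_0>0$.
\item[(2)] For distinct sections $P,Q$,
\begin{align*}
h(P)&=\frac{2g-2}g|P|^2+\frac w{4g(g-1)}+G(P,P),\\
0\le P\cdot Q&=\frac{|P|^2+|Q|^2}g-2\langle P,Q\rangle-\frac w{4g(g-1)}-G(P,Q).
\end{align*}
\item[(3)] The kernel $G$ is positive semidefinite, $G(P,P)\le19w$, and $w\le w_0\le76gw$.
\end{enumerate}
\end{thm}

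\begin{proof}
Part (1) is due to Szpiro \cite{Szp}. Part (2) follows from the admissible Hodge index and adjunction formulas; see \cite[Theorem 2.7 and \S2.6]{YYZ}.

In (3), $\sum c_ic_jg_v(P_i,P_j)$ is the Dirichlet energy of $\sum c_ig_v(P_i,\cdot)$, so it is non-negative. Let $\varphi_v$ be Zhang's invariant \cite{Zh10}. By \cite{LSW}, we have $\sup g_v\le\frac{15}4\varphi_v$ and $w\ge\frac{g-1}{2g+1}\sum_v\varphi_v$. Hence $\sum_v\sup g_v\le19w$. Finally, by \cite{Zh93,Zh10}, $w_0-w$ is the sum over $v$ of the integrals of $g_v(x,x)$ against positive measures of mass $4g-4$.
\end{proof}

\subsection{Slopes}

For a vector bundle $\CE$ on a curve, let $\mu_{\min}$ and $\mu_{\max}$ be the extreme Harder--Narasimhan slopes. Let $\bmin(\CE)$ be the infimum of $\deg\CN/\deg f$ over finite covers $f$ and quotient line bundles $\CN$ of $f^*\CE$. Put $\bmax(\CE)=-\bmin(\CE^\vee)$.

We use the following standard facts \cite{Bar,Lan}. The number $\bmin(\CE)$ equals $\mu_{\min}(\CE)$ in characteristic zero, and $\lim_ep^{-e}\mu_{\min}(\mathrm{Fr}^{e*}\CE)$ in characteristic $p$. It is additive on tensor products, and $\bmin\le\mu_{\min}\le\mu_{\max}\le\bmax$.

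For a sum $D$ of distinct sections, put $\CQ_D=\pi_*(\omega^{\otimes2}(D))$.

\begin{lem}\label{slopes}
\begin{enumerate}
\item[(1)] We have $\deg R\pi_*\omega^{\otimes a}\ge0$ for all integers $a$. For $a\ge1$,
$$-a^2w_0\le\bmin(\pi_*\omega^{\otimes a})\le\bmax(\pi_*\omega^{\otimes a})\le\frac{aw_0}{2g-2}.$$
\item[(2)] If $D$ consists of $d$ sections of height at most $t$, then $\CQ_D$ has rank $3g-3+d$, and
$$\bmin(\CQ_D)\ge-4w_0,\qquad\deg\CQ_D\le2w_0+\tfrac12d(d+3)t.$$
\item[(3)] For a section $P$, $\mu_{\min}(\pi_*\omega(-P))\ge-h(P)-w_0$.
\item[(4)] The cokernel of $\pi_*\omega\to\omega|_P$ has length at most $70gw_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\lambda=\deg\pi_*\omega$, which is non-negative by Noether's formula. Riemann--Roch gives $\deg R\pi_*\omega^{\otimes a}=\lambda+\frac12a(a-1)w_0$.

A line subbundle $\CN\subset\pi_*\omega^{\otimes a}$ makes $a\omega-\pi^*\CN$ effective. Intersecting with $\omega$ gives $(2g-2)\deg\CN\le aw_0$. The same holds after base change, which proves the upper bound. In particular $\lambda\le w_0$. The kernel of a line quotient has rank at most $(2a-1)(g-1)$, hence normalized degree at most $a^2w_0$. This proves the lower bound.

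(2) The sheaves $R^1\pi_*\omega^{\otimes2}(D')$ vanish for $0\le D'\le D$. So $\CQ_D/\CQ_0$ is an iterated extension of the line bundles $\omega(P_1+\dots+P_{i-1})|_{P_i}$, whose degrees are non-negative. This gives the rank and the slope bound. Also
$$\deg\CQ_D=\lambda+w_0+\tfrac32\,\omega\cdot D+\tfrac12\,D\cdot D.$$
The Hodge index theorem for $D-\frac d{2g-2}\omega$ gives $D\cdot D\le d\,(\omega\cdot D)\le d^2t$.

(3) This bundle has rank $g-1$ and degree at least $-h(P)$. By (1), its subsheaves have degree at most $w_0$.

(4) The map $\pi_*\omega^{\otimes4}\to\omega^{\otimes4}|_P$ is surjective. It therefore suffices to bound the length of the cokernel of
$$\pi_*\omega\otimes\pi_*\omega^{\otimes3}\longrightarrow\pi_*\omega^{\otimes4}.$$
This map is generically surjective by the base-point-free pencil trick. By (1), its image has slope at least $-10w_0$, and its target has slope at most $2w_0/(g-1)$. Both have rank $7(g-1)$.
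\end{proof}

\section{Ranges of heights}

This section proves our substitute for Vojta's inequality. We keep the setting of \S\ref{setting}.

\begin{thm}\label{ranges}
Let $\Sigma$ be a finite set of sections, of rank at most $r$. Suppose that there is a linear form $\kappa$ on $H^0(C,\omega^{\otimes2}(\Sigma))$ such that
\begin{enumerate}
\item[(a)] $\kappa(\beta\,dF/F)=0$ for all $\beta\in H^0(C,\omega)$ and all units $F$ on $C\setminus\Sigma$;
\item[(b)] $\kappa$ is nonzero on $H^0(C,\omega^{\otimes2}(P))$ for every $P\in\Sigma$.
\end{enumerate}
Then the numbers $h(P)+2w_0$, for $P\in\Sigma$, lie in at most $5M$ intervals of the form $[T,10^5M^6T]$.
\end{thm}

\subsection{The Kodaira--Spencer form}

\begin{lem}\label{ks}
A finite set $\Sigma$ of moving points on a curve over a differential field admits a linear form satisfying (a) and (b). These properties persist under extension of the field.
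\end{lem}

\begin{proof}
Let $\kappa$ be the Serre dual of $\KS(C,\Sigma)$. Then (b) says exactly that the points are moving.

The class is represented by $\partial_i-\partial_j$, where the $\partial_i$ are local lifts of $\partial$ preserving the ideal of $\Sigma$. If $F$ is a unit outside $\Sigma$, each $\partial_iF/F$ is regular. The product of the class with $dF/F$ is therefore the coboundary $\partial_iF/F-\partial_jF/F$, which vanishes in $H^1(C,\mathcal O_C)$. This gives (a).

Over a larger field, each unit on $C\setminus\Sigma$ is a constant multiple of a unit defined over the original field. This gives the last assertion.
\end{proof}

\subsection{Quantitative Grauert inequality}

\begin{prop}\label{grauert}
Every section $P$ satisfies $h(P)\le1536g^4\,(\bmin(\CQ_P)+9w_0)$.
\end{prop}

We first record a fact about the geometric generic fiber.

\begin{lem}\label{ample}
Let $0\to\mathcal O_C\to E\to\omega_C\to0$ be a non-split extension over an algebraically closed field. Then $\bmin(E)\ge\frac12$.
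\end{lem}

\begin{proof}
Suppose that $E$ is unstable. Its destabilizing line bundle has positive degree, so it maps non-trivially to $\omega_C$. This map is not an isomorphism, so the degree is at most $2g-3$. Thus $\bmin(E)\ge1$.

If $E$ is semistable, and in characteristic $p$ remains so under all Frobenius pull-backs, then $\bmin(E)=g-1$.

In the remaining case, let $e\ge1$ be least such that $\mathrm{Fr}^{e*}E$ is unstable, with destabilizing subbundle $L_1$ and quotient $L_2$. Since $L_1$ does not descend, the canonical connection gives a nonzero map $L_1\to L_2\otimes\omega_C$. Hence $\bmin(E)=p^{-e}\deg L_2\ge(g-1)(1-p^{-e})\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{grauert}]
Consider a quotient line bundle $\CQ_P\to\CN$ of degree $\nu$, after a finite base change. All quantities scale by the degree of the base change, and regularity of $X$ will not be used. So we keep the same notation. Since $\nu\ge-4w_0$, it is enough to show
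\begin{equation}\label{goal}
h(P)\le1536g^4(|\nu|+w_0).
\end{equation}

If the quotient map kills $\CQ_0$, then $\CN=\omega|_P$ and $\nu=h(P)$. Assume that it does not. Relative duality identifies $\mathrm{Hom}(\CQ_P,\CN)$ with $\mathrm{Ext}^1(\omega(P),\pi^*\CN)$. Pulling the resulting extension back along $\omega\to\omega(P)$ gives
$$0\longrightarrow\pi^*\CN\longrightarrow\CE\longrightarrow\omega\longrightarrow0.$$
Its generic fiber $E$ is non-split. It splits along $P$, because $\omega\to\omega(P)$ vanishes there. So there is a surjection $\CE|_P\to\CN$.

Put $m=8g$ and $\CF=\mathrm{Sym}^m\CE\otimes\omega^{-1}$. By Lemma \ref{ample}, $\mu_{\min}(\mathrm{Sym}^mE)\ge4g$. Hence $\mathrm{Sym}^mE$ has no nonzero map to $\omega_C^{\otimes2}(P)$, which has degree $4g-3$. By Serre duality, $H^1(C,\CF(-P))=0$. Thus $R^1\pi_*\CF$ is torsion, and the map
$$\pi_*\CF\longrightarrow\CF|_P\longrightarrow\CN^{\otimes m}\otimes\omega^{-1}|_P$$
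is nonzero. Its target has degree $m\nu-h(P)$.

The bundle $\CF$ is filtered with quotients $\omega^{\otimes a}\otimes\pi^*\CN^{\otimes(m-1-a)}$ for $-1\le a\le m-1$. Lemma \ref{slopes}(1) gives
$$\deg\pi_*\CF\ge\deg R\pi_*\CF\ge-\sum_a|2a-1|(g-1)m|\nu|\ge-gm^3|\nu|.$$
It also gives $\mu_{\max}(\pi_*\CF)\le m(|\nu|+w_0)$, and the rank of $\pi_*\CF$ is at most $gm^2$. So the kernel of the map above has degree at most $gm^3(|\nu|+w_0)$. Therefore
$$m\nu-h(P)\ge-2gm^3(|\nu|+w_0),$$
and \eqref{goal} follows because $3gm^3=1536g^4$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{ranges}]
Let $\FF$ be the prime field, and let $\Gamma\subset\mathrm{Pic}(C)$ be the group generated by $\Sigma$. It has rank at most $r+1$. In characteristic $p$, its $p$-torsion has dimension at most $g$. So $\dim_\FF(\Gamma\otimes\FF)\le M+1$.

Choose a basis of $\Gamma\otimes\FF$ from $\Sigma$ greedily, in order of increasing height. For $t\ge0$, let $D_t$ be the sum of the basis points of height at most $t$. Let $\CW_t$ be the largest subsheaf of $\CQ_{D_t}\cap\ker\kappa$ with $\mu_{\min}\ge-t$. It is a step of the Harder--Narasimhan filtration, and it is saturated in $\CQ_{D_t}$.

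Both $D_t$ and $\CW_t$ increase with $t$ and are right-continuous. The first jumps at most $M+1$ times. The rank of the second jumps at most $3g-2+M$ times. So $[0,\infty)$ splits into at most $5M$ intervals on which the pair $(D_t,\CW_t)$ is constant.

Let $P\in\Sigma$, and let $t$ be the left endpoint of the interval containing $h(P)+w_0$. It suffices to prove
\begin{equation}\label{near}
h(P)+2w_0\le10^5M^6(t+w_0).
\end{equation}
We may assume $h(P)>t$. Then $P$ is not a basis point, and its class lies in the span of the points of $D_t$.

This relation gives a unit $F$ on $C\setminus\Sigma$ for which a scalar multiple $\eta$ of $dF/F$ has residue $1$ at $P$ and no poles outside $D_t+P$. In characteristic $p$, zeros and poles of order divisible by $p$ contribute nothing to $dF/F$. The relative form $dF/F$ has no vertical poles, since the fibers are reduced. Thus $\eta\in H^0(X,\omega(D_t+P))$.

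By (a), multiplication by $\eta$ sends $\pi_*\omega(-P)$ into $\CQ_{D_t}\cap\ker\kappa$. Lemma \ref{slopes}(3) then gives
$$\eta\cdot\pi_*\omega(-P)\subset\CW_{h(P)+w_0}=\CW_t.$$

Put $\CG=\CQ_{D_t}/\CW_t$. For $\theta\in H^0(C,\omega^{\otimes2}(P))$, choose $\beta\in H^0(C,\omega)$ such that $\theta-\beta\eta$ is regular at $P$. By the last inclusion, the class of $\theta-\beta\eta$ in the generic fiber of $\CG$ does not depend on $\beta$. The linear map so defined preserves $\kappa$, so it is nonzero by (b).

Let $Z$ be the divisor on $B$ defined by the cokernel of $\pi_*\omega\to\omega|_P$. If $\theta$ is a local section of $\CQ_P(-Z)$, then $\beta$ can be taken to be a local section of $\pi_*\omega$. We obtain a nonzero map $\CQ_P(-Z)\to\CG$. Lemma \ref{slopes}(4) yields
$$\bmin(\CQ_P)\le\mu_{\max}(\CG)+70gw_0.$$

The bundle $\CQ_{D_t}$ has rank at most $4M$, so $\deg\CW_t\ge-4Mt$. Also $\mu_{\min}(\CG)\ge-4w_0$. By Lemma \ref{slopes}(2), every subsheaf of $\CG$ has degree at most
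$$2w_0+\tfrac12(M+1)(M+4)t+4Mt+16Mw_0\le5M^2t+17Mw_0.$$
Hence $\bmin(\CQ_P)\le5M^2t+87Mw_0$. Proposition \ref{grauert} now gives \eqref{near}.
\end{proof}

\section{Inseparable points}

Here $k$ is algebraically closed of characteristic $p>0$, $L=k(t)^{\mathrm{sep}}$, and $\Omega=\overline L$. Let $C/L$ be a curve of genus $g\ge2$ such that $C_\Omega$ does not descend to $k$. The \emph{level} of $P\in C(\Omega)$ is the least $e\ge0$ with $P\in C(L^{1/p^e})$. Put $u=5gM$, so that $u\ge5g^2\ge20$.

\begin{thm}\label{levels}
The points of a finite subset of $C(\Omega)$ of rank at most $r$ have at most $3u^{12}$ different levels.
\end{thm}

We use B\'ezout's inequality in the following form \cite[\S12.3]{Ful}. Over any field, a reduced irreducible component of a subscheme of $\mathbb A^n$ cut out in degree at most $\delta$ has degree at most $\delta^n$.

\subsection{Recovering a point from a jet}

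Let $z_1,\dots,z_g$ be local parameters of $J$ at $0$, defined over $L$. Let $\beta_1,\dots,\beta_g$ be the corresponding regular forms on $C$. If $\beta_1(P)\ne0$, the germ of $C-P$ at $0$ is given by equations
$$z_l=b_l(P)z_1+c_l(P)z_1^2+\cdots.$$
For any arc $z_l=x_l\epsilon+y_l\epsilon^2+\cdots$ on this germ with $x_1\ne0$, we have
\begin{equation}\label{jet}
b_l(P)=x_l/x_1,\qquad c_l(P)=(x_1y_l-x_ly_1)/x_1^3.
\end{equation}

\begin{lem}\label{model}
There are $L$-linear combinations $f_1,f_2$ of the $b_l,c_l$ such that $(1:f_1:f_2)$ maps $C$ birationally onto a plane curve $\{F_0=0\}$ of degree $d\le6g$.
\end{lem}

\begin{proof}
Apply \eqref{jet} to the arcs given by a local coordinate on $C$. This shows that $b_l=\beta_l/\beta_1$, and that $c_l$ is a rational function with poles bounded by $3\operatorname{div}(\beta_1)$. By the primitive element theorem, it suffices to show that the $b_l,c_l$ generate the function field. This is clear unless $C$ is hyperelliptic.

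In the hyperelliptic case let $\iota$ be the involution. Pull $z_l/z_1$ back by the difference map $C\times C\to J$. The result is regular near $(P,P)$ and restricts to $b_l$ on the diagonal. The two axes through $(P,P)$ map to $C-P$ and to $P-C=C-\iota P$. On them, $dz_1$ has the values $\beta_1$ and $-\beta_1$ at $(P,P)$. Adding the derivatives along the axes gives
$$db_l=(c_l-\iota^*c_l)\,\beta_1.$$
The $b_l$ generate the fixed field of $\iota$, over which the function field is separable. So some $db_l$ is nonzero, and the corresponding $c_l$ is not fixed by $\iota$.
\end{proof}

\subsection{Frobenius twists dominated by one variety}

\begin{prop}\label{twists}
Let $Y\subset\mathbb A^u_\Omega$ be an irreducible variety. Let $S$ be the set of $e\ge0$ for which some triple $\Phi_e$ of polynomials of degree at most $3$ defines a dominant rational map $Y\dashrightarrow\{F_0^{(p^e)}=0\}$. Then $\#S\le u^4(2u^8+1)$.
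\end{prop}

\begin{proof}
\emph{Step 1: a rigid plane model.} Consider the affine subspaces, defined over $k$, of the space of ternary forms of degree $d$. Choose one, $V$, of least dimension such that $V(\Omega)$ contains an irreducible form $F$ defining a curve birational to $C_\Omega$. Some coefficient $s$ of $F$ lies outside $k$.

A birational map from $\{F_0=0\}$ to $\{F=0\}$ is given by a triple $H$ of forms of degree $2d$. To see this, let $\CL,\CL'$ be the two hyperplane bundles on $C$. Forms of degree $2d$ give a subspace of codimension $\delta=\binom{d-1}2-g$ in $H^0(\CL^{\otimes2d})$. Moreover,
$$h^0(\CL^{\otimes2d}\otimes\CL'^{-1})\ge2d^2-d+1-g>3\delta.$$
So some nonzero section multiplies all three coordinates of the second model into that subspace.

Let $\mathcal P$ be the affine space over $k$ of all triples $\xi=(\Phi',H',F')$ with the same degree bounds as $(\Phi_e,H,F)$. Then
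$$\dim\mathcal P\le3\binom{u+3}3+3\binom{12g+2}2+\binom{6g+2}2<u^3.$$
The polynomial $\Psi(\xi,y)=F'(H'(\Phi'(y)))$ has total degree at most $300g^2\le2^u$. For $e\in S$ and $q=p^e$, put
$$W_e=\{\xi\in\mathcal P_\Omega:\ F'\in V^{(q)},\ \Psi(\xi,\cdot)=0\text{ on }Y\},\qquad\xi_e=(\Phi_e,H^{(q)},F^{(q)})\in W_e.$$

\emph{Step 2: $F'$ is constant on a neighborhood $U_e$ of $\xi_e$ in $W_e$.} Let $W\subset W_e$ be an irreducible curve through $\xi_e$, and put $\Omega'=\overline{\Omega(W)}$. At the generic point of $W$, the form $F'$ is geometrically irreducible and $H'\circ\Phi'$ is non-constant on $Y$, because both conditions are open. The normalization $C'/\Omega'$ of $\{F'=0\}$ has genus at least $g$, because geometric genus cannot rise under specialization.

Since $Y_{\Omega'}$ dominates $C'$, so does $T_{\Omega'}$ for some curve $T/\Omega$. By the theorem of de Franchis--Severi, valid in every characteristic \cite{Kani}, a curve has only finitely many separable quotients of genus at least $2$. The curve $C'$ is a Frobenius twist of such a quotient. Its moduli point therefore has a finite orbit under $\mathrm{Aut}(\Omega'/\Omega)$, and $C'$ descends to $\Omega$.

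Replace $W$ by a smooth finite cover. There is then a birational map over $W$ from $C'\times W$ to the family of plane curves. Resolve it by blowing up points. Over $\xi_e$, the fiber consists of $C'$ and rational curves, and it pushes forward to the reduced non-rational curve $\{F^{(q)}=0\}$. Hence $C'\cong C^{(q)}$. Thus $F'$ is a plane model of $C^{(q)}$ at all but finitely many points of $W$.

If a coefficient of $F'$ were non-constant on $W$, it would take a value in $k$ at one of these points. A proper affine $k$-subspace of $V^{(q)}$ would then contain a model of $C^{(q)}$. Undoing the twist contradicts the choice of $V$.

\emph{Step 3: counting parameters.} Choose an affine $k$-subspace $\mathcal P_e\subset\{F'\in V^{(q)}\}$ of least dimension that meets $U_e$. By the argument just given, the intersection is finite. Fix a point $\xi_e'$ in it.

Take $n=u^3$ general points $y_1,\dots,y_n\in Y(\Omega)$. For every $\xi$, the equations $\Psi(\xi,y_j)=0$ imply that $\Psi(\xi,\cdot)$ vanishes on $Y$. Indeed, the tuples $(\xi,y_1,\dots,y_n)$ violating this implication form a set of dimension at most $\dim\mathcal P+n(\dim Y-1)<\dim Y^n$.

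Suppose that the proposition fails. Then $S$ contains $e_1<\dots<e_m$ with $m=u^4+1$ and $e_{i+1}-e_i>2u^8$. Consider the $k$-scheme
$$\{(y_1,\dots,y_n,\zeta_1,\dots,\zeta_m):\ \Psi(\zeta_i,y_j)=0\text{ for all }i,j\}\subset\mathbb A^{u^4}\times\prod_i\mathcal P_{e_i}.$$
The chosen $y_j$ and the $\xi'_{e_i}$ give a point of it which is isolated in its fiber over $\mathbb A^{u^4}$. A component through this point therefore has dimension at most $u^4$. There are at most $2u^7$ variables, so its degree is at most $\Delta=2^{2u^8}$.

Project this component to $\mathbb A^m$, taking from each $\zeta_i$ the coefficient of $F'$ that corresponds to $s$. The image lies in a hypersurface over $k$ of degree at most $\Delta$, and it contains $(s^{p^{e_1}},\dots,s^{p^{e_m}})$. But $p^{e_{i+1}}>\Delta p^{e_i}$, so distinct monomials of degree at most $\Delta$ evaluate to distinct powers of $s$. This contradicts $s\notin k$.
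\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{levels}]
Choose one point $P_i$ of each level $e_i\ge u^2$ that occurs, and put $q_i=p^{e_i}$. Choose the parameters $z_l$ so that $\beta_1(P_i)\ne0$ for all $i$. Embed $C$ in $J$ by a point of $C(L)$.

Put $L_0=L^{p^{u^2}}$. This field is separably closed, and all the twists by $q_i$ are defined over it. The point $Q_i=P_i^{(q_i)}$ of $C^{(q_i)}$ is rational over $L$ and not over $L^p$. Hence
\begin{equation}\label{deg}
[L_0(Q_i):L_0]=p^{u^2}.
\end{equation}

The subgroup of $J(\Omega)$ generated by the $P_i$ needs at most $r+1+2g$ generators. So $Q=(Q_i)$ lies in the image $A$ of a homomorphism $J^{r+1+2g}\to\prod_iJ^{(q_i)}$, given by an integer matrix followed by relative Frobenius maps. We have $2\dim A\le u$. By Chow's theorem \cite{Con}, abelian subvarieties descend along purely inseparable extensions. So $A$ is defined over $L_0$.

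Let $\sigma:L\to L[\epsilon]/(\epsilon^3)$ be the $k$-homomorphism lifting the identity with $\sigma(t)=t+\epsilon$. It fixes $L_0$. Thus $\sigma(Q)-Q$ is a $2$-jet on $A$ at $0$. In local parameters over $L_0$, it is a point $y\in\mathbb A^u(L)$, where we add zero coordinates if necessary.

The projection of this jet to $J^{(q_i)}$ is an arc on $C^{(q_i)}-Q_i$. Its tangent vector is nonzero, since $Q_i$ is not rational over $L^p$. Its coefficients of order one are linear in $y$, and those of order two have degree at most $2$ in $y$. By \eqref{jet}, there are polynomials $\Phi_{i0},\Phi_{i1},\Phi_{i2}$ over $L_0$, of degree at most $3$, with $\Phi_{i0}(y)\ne0$ and
$$\Phi_{ij}(y)/\Phi_{i0}(y)=f_j^{(q_i)}(Q_i)\qquad(j=1,2).$$

Let $Z$ be a reduced irreducible component, containing $y$, of the $L_0$-scheme defined by all the equations $F_0^{(q_i)}(\Phi_{i0},\Phi_{i1},\Phi_{i2})=0$. It has degree at most $(18g)^u$. The variety $Y=(Z_\Omega)_{\mathrm{red}}$ is irreducible.

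Suppose that $\Phi_{i1}/\Phi_{i0}$ is constant on $Y$. As an element of $L_0(Z)$, it is then algebraic over $L_0$, of degree at most $\deg Z$. The same bound holds for its value $f_1^{(q_i)}(Q_i)$. Since $f_1$ has degree at most $6g$,
$$[L_0(Q_i):L_0]\le6g(18g)^u<2^{u^2}.$$
This contradicts \eqref{deg}.

So $Y$ dominates each curve $\{F_0^{(q_i)}=0\}$. By Proposition \ref{twists}, the number of levels is at most $u^2+u^4(2u^8+1)\le3u^{12}$.
\end{proof}

\section{Counting points}

\subsection{A bound from sphere packing}

For $n\ge3$, let $p_j$ be the Gegenbauer polynomials of $S^{n-1}$, orthonormal for the probability measure. They satisfy
$$xp_j=a_jp_{j+1}+a_{j-1}p_{j-1},\qquad a_j^2=\frac{(j+1)(j+n-2)}{(2j+n)(2j+n-2)}\ge\frac{j(j+n)}{(2j+n)^2}.$$
Each $p_j(\langle v,v'\rangle)$ is a positive semidefinite kernel on the sphere. Products of the $p_j$ are non-negative combinations of the $p_j$. The number $p_j(1)^2$ is the dimension of the space of harmonics of degree $j$.

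Let $\lambda_{n,\ell}$ be the largest eigenvalue of the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $a_0,\dots,a_{\ell-1}$. The next lemma allows a positive semidefinite error, which will absorb the Green functions.

\begin{lem}\label{code}
Let $v_1,\dots,v_N\in\mathbb R^n$ be unit vectors, and let $(G_{ij})$ be positive semidefinite with $G_{ii}\le\gamma$. Suppose that $\langle v_i,v_j\rangle+G_{ij}\le s$ for $i\ne j$, where $0\le s<\lambda_{n,\ell}$. Then
$$N\le\frac{1+\gamma}{\lambda_{n,\ell}-s}\binom{n+\ell}\ell.$$
\end{lem}

\begin{proof}
Let $(c_0,\dots,c_\ell)$ be a non-negative unit eigenvector for $\lambda=\lambda_{n,\ell}$, and put $f=\sum c_jp_j$. Then $(x-\lambda)f=a_\ell c_\ell p_{\ell+1}$. So $f^2-1$ and $(x-\lambda)f^2$ are non-negative combinations of the $p_j$.

Write $x_{ij}=\langle v_i,v_j\rangle$. By Schur's product theorem, $\sum f(x_{ij})^2G_{ij}\ge0$. Hence
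$$(\lambda-s)N^2\le\sum_{i,j}f(x_{ij})^2(x_{ij}-s+G_{ij})\le Nf(1)^2(1+\gamma).$$
Finally $f(1)^2\le\sum_{j\le\ell}p_j(1)^2\le\binom{n+\ell}\ell$.
\end{proof}

From now on $n=r+3$ and $\tau=1/(3g^2)$. For $\ell=\lceil\tau n\rceil+14$, the last $15$ rows and columns of the matrix give
$$\lambda_{n,\ell}\ge\frac{2\sqrt{\tau(1+\tau)}}{1+2\tau}\cos\frac\pi{16}\ge\frac{2\sqrt{13}}{7g}\cos\frac\pi{16}>\frac{1.01}g.$$
If $n\le0.98g^2$, then also $\lambda_{n,1}=n^{-1/2}>1.01/g$.

\subsection{Moving points}

\begin{proof}[Proof of Theorem \ref{moving}]
Let $\Sigma$ be a nonempty finite set of the points to be counted. We choose $k\subset\overline K$ by Lemma \ref{constants}, in one of two ways.

If $C$ is non-isotrivial, let $k$ avoid a transcendental coordinate of its moduli point.

Otherwise $C$ becomes constant over $K^{\mathrm{sep}}$, since schemes of isomorphisms between curves of genus at least $2$ are unramified. Each moving point then has a transcendental coordinate. Let $k$ avoid one such coordinate for each point of $\Sigma$.

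Take a function field $k(B)\subset\overline K$ over which $C$, $\Sigma$ and the linear form of Lemma \ref{ks} are defined, with semistable reduction. Theorem \ref{ranges} then applies. The points of $\Sigma$ span a Euclidean space of dimension at most $r+1$, after dividing by the kernel of the pairing.

Consider the non-isotrivial case, in which $w>0$.

\emph{Small points.} Suppose that $N$ points satisfy $|P|^2\le w/(16g)$. Sum the inequality of Theorem \ref{known}(2) over ordered pairs, and use the positivity of $\langle\cdot,\cdot\rangle$ and $G$. This gives
$$(N-1)\frac w{8g^2}\le\frac w{8g}+19w,$$
so $N\le153g^2$.

\emph{Other points.} Distribute the remaining points among the shells
$$1.21^i\frac w{16g}<|P|^2\le1.21^{i+1}\frac w{16g},\qquad i\ge0.$$
For these points, Theorem \ref{known} gives $|P|^2\le h(P)+2w_0\le2600g^2|P|^2$. By Theorem \ref{ranges}, the numbers $|P|^2$ lie in $5M$ intervals with endpoints in ratio $2.6\cdot10^8M^8\le M^{36}$. So at most $1000M\log M$ shells are occupied.

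Distinct points in the same shell satisfy
$$\frac{\langle P,Q\rangle}{|P||Q|}+\frac{G(P,Q)}{2|P||Q|}\le\frac{1.1+1.1^{-1}}{2g}<\frac{1.005}g.$$
In the $i$-th shell, Lemma \ref{code} applies with $\gamma=152g\cdot1.21^{-i}$. These values of $\gamma$ sum to less than $876g$. Therefore
$$\#\Sigma\le153g^2+200g\,(1000M\log M+876g)\binom{n+\ell}\ell\le5\cdot10^5gM\log M\binom{n+\ell}\ell.$$

In the isotrivial case, $w=w_0=0$, $G=0$, and $|P|>0$ on $\Sigma$. The same count applies to the shells $1.21^i<|P|^2\le1.21^{i+1}$, $i\in\mathbb Z$, with $\gamma=0$ and no small points.

\emph{Simplifying the bound.} Put $b=(1+\tau)(1+1/\tau)^\tau$ and $c_2=1+\log(2g)/g^2$. We claim that
$$\log c_2-\log b\ge\frac1{100g^2}.$$
For $g=2$, we have $\log c_2>0.2975$ and $\log b<0.2938$. For $g\ge3$, we have $g^2\log c_2\ge0.9\log(2g)$ and $g^2\log b\le\frac23\log(2g)+\frac14$. This proves the claim. Maximizing $x^a\exp(-x/(100g^2))$ now gives, for $a>0$,
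\begin{equation}\label{absorb}
M^ab^r\le1.01\Big(\frac{100ag^2}{\exp(1)}\Big)^ac_2^r.
\end{equation}

The binomial theorem gives
$$\binom{n+\ell}\ell\le(1+\tau)^n(1+1/\tau)^\ell\le(3g^2+1)^{15}b^{r+3}.$$
Since $3.25^{15}<4.8\cdot10^7$ and $b^3<2.5$, the first bound of the theorem is at most
\begin{equation}\label{onelevel}
6\cdot10^{13}g^{31}M^2b^r.
\end{equation}
By \eqref{absorb} with $a=2$, this is at most $10^{18}g^{35}c_2^r$.
\end{proof}

\subsection{All points}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $K$ is algebraically closed. It suffices to bound the size of a finite set $\Sigma\subset C(K)$ of rank at most $r$. Let $t_0$ be a coordinate of the moduli point of $C$ that is transcendental over the prime field.

In characteristic zero, choose a derivation with $\partial t_0=1$. Then $\KS(C)\ne0$, so Theorem \ref{moving} applies to all points.

In characteristic $p$, choose $k\not\ni t_0$ by Lemma \ref{constants}. The field $K$ is the union of the fields $k(t_0^{1/p^j})^{\mathrm{sep}}$, $j\in\mathbb Z$. Every field of definition of $C$ contains $t_0$. So there is a smallest of these fields, say $L=k(t)^{\mathrm{sep}}$, over which $C$ has a model.

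This model has $\KS(C)\ne0$ for $d/dt$. Otherwise $d/dt$ would lift to $C$. The $p$-th power of the lift would be a global vector field, hence zero, and Cartier descent would give a model over $L^p$.

Thus points of level $0$ are moving over $L$. A point of level $e\ge1$ is moving over $L^{1/p^e}$ for $d/d(t^{1/p^e})$, since the curve is defined over the constants of this derivation and the point is not. So \eqref{onelevel} bounds the number of points of $\Sigma$ of each level. By Theorem \ref{levels} and \eqref{absorb} with $a=14$,
$$\#\Sigma\le3(5gM)^{12}\cdot6\cdot10^{13}g^{31}M^2b^r\le5\cdot10^{22}g^{43}M^{14}b^r\le10^{61}g^{71}c_2^r.\qedhere$$
\end{proof}

\section{Curves with many moving points}

We prove Theorem \ref{sharp} with Artin--Schreier curves of the type studied by van der Geer--van der Vlugt \cite{GV}.

Let $\phi$ be the cubing map of $\overline\FF_3$. The twisted ring $\overline\FF_3[\phi,\phi^{-1}]$ has the anti-involution $(c\phi^i)^*=\phi^{-i}c$.

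\begin{lem}\label{factor}
For $j\ge1$, at least $3^{j^2/2}$ elements $A=\sum_{i=0}^ja_i\phi^i$ with $a_i\in\FF_{3^{8j}}$ satisfy $A^*A=\phi^j+\phi^{-j}$.
\end{lem}

\begin{proof}
Let $S=\sum_{|l|\le i}c_l\phi^l$ be self-adjoint of degree $i\ge1$. Its kernel has $3^{2i}$ elements. If $S(1)=0$, then
$$S=-\sum_{l=1}^i(\phi^l-1)^*c_l(\phi^l-1),$$
and each $\phi^l-1$ is divisible by $\phi-1$. Apply this to $vSv$ for a nonzero $v\in\ker S$. We find, for every line in $\ker S$, a factorization $S=A_1^*S_1A_1$. Here $A_1$ has degree one and has that line as kernel, and $S_1$ is self-adjoint of degree $i-1$.

Starting from $S=\phi^j+\phi^{-j}$ and iterating, we get factorizations $S=A^*cA$ with $A$ monic of degree $j$ and $c$ a scalar. They arise from $\prod_{i\le j}(3^{2i}-1)/2$ distinct flags, each ending in $\ker A$. A space of dimension $j$ has $\prod_{i\le j}(3^i-1)/2$ complete flags. So there are at least $\prod_{i\le j}(3^i+1)$ different kernels.

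These kernels lie in $\ker S\subset\FF_{3^{4j}}$. So $A$ and $c=a_0^{-1}$ are defined over that field. Replace $A$ by $\sqrt c\,A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Put $j=m^2$ and $q=3^{8m^3}$, so that $\FF_{3^{8j}}\subset\FF_q$. Consider the curves
$$C:\ y^3-y=x^{q+1},\qquad T:\ z^3-z=t^{3^jq+1}+t^{3^{-j}q+1}$$
over $\overline\FF_3$. Their genera are $g=q$ and $3^jq$.

Let $A$ be as in Lemma \ref{factor}. Modulo polynomials of the form $f^3-f$,
$$A(t)^{q+1}=\sum_{i,l}a_ia_l\,t^{3^iq+3^l}\equiv\sum_{i,l}(a_ia_l)^{3^{-l}}t^{3^{i-l}q+1}=t^{3^jq+1}+t^{3^{-j}q+1}.$$
The last equality restates $A^*A=\phi^j+\phi^{-j}$. So there is a morphism $T\to C$ of the form $(t,z)\mapsto(A(t),z+f_A(t))$.

Over $K=\overline\FF_3(T)$ with the derivation $d/dt$, this morphism is a moving point, because $a_0\ne0$. We obtain at least $3^{m^4/2}=g^{m/16}$ such points.

Each morphism sends the point at infinity of $T$ to the point at infinity of $C$. Take $\alpha$ to be the latter. All our points then lie in $\Lambda=\mathrm{Hom}(J_T,J_C)\subset J_C(K)$. This group has rank at most $4g\cdot3^jg=4g^{2+1/(8m)}$.
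\end{proof}

\end{document}
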